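\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Kin}{K_{\mathrm{in}}}
\newcommand{\Kout}{K_{\mathrm{out}}}

\title{Discontinuity of asymptotic entropy on discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Do the asymptotic entropy and the rate of escape of a random walk on a group depend continuously on the step distribution, when its support is a fixed finite set? The answer is known to be positive for several large classes of groups. We show that it is negative in general. More precisely, we construct a group with four generators on which, for every finite generating support, both quantities are discontinuous at Lebesgue-almost every step distribution. They cannot be discontinuous everywhere, since they are upper semi-continuous. The group is a permutational lamplighter, built from an action whose induced Markov chain is recurrent when a certain drift vector has rational slope, and transient for almost every slope. The step distributions involved are not symmetric.
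\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The continuity problem}

Let $G$ be a finitely generated group with a word length $|\cdot|$, and let $\mu$ be a finitely supported probability measure on $G$. The associated random walk is the product $X_n$ of $n$ independent samples from $\mu$. Two numbers summarize its large-scale behavior, the \emph{asymptotic entropy} and the \emph{rate of escape}:
\begin{equation}
\label{def:hl}
h(\mu):=\lim_{n\to\infty}\frac{H(X_n)}{n},\qquad \ell(\mu):=\lim_{n\to\infty}\frac{\EE|X_n|}{n}.
\end{equation}
Here $H$ denotes Shannon entropy. By sub-additivity, both limits exist and are infima over $n$. The first was introduced by Avez \cite{Avez}. It is the almost-sure growth rate of the information content of $X_n$, and it vanishes exactly when the Poisson boundary of the walk is trivial \cite{Der,KV}.

Closed formulas for $h$ and $\ell$ are rare, so one would at least like to know that a small error on $\mu$ produces a small error on these numbers. The natural setting for this question is the open simplex
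\[
\cP(S):=\Big\{\mu\colon S\to(0,1]\ :\ \sum_{s\in S}\mu(s)=1\Big\}
\]
of probability measures with a prescribed finite support $S\subset G$:
\begin{center}
\emph{Are $h$ and $\ell$ always continuous on $\cP(S)$?}
\end{center}
We refer to Erschler \cite{Ers}, Erschler and Kaimanovich \cite{EK}, and Amir, Angel and Vir\'ag \cite{AAV} for early discussions of continuity, and to Silva \cite{Silva} for a recent account.

There is a substantial body of positive results. On non-elementary hyperbolic groups, the two functions were shown to be continuous by Erschler and Kaimanovich \cite{EK}, Lipschitz by Ledrappier \cite{Led}, differentiable by Mathieu \cite{Mat15}, and analytic by Gou\"ezel \cite{Gou}. Mathieu and Sisto \cite{MS} obtained regularity on acylindrically hyperbolic groups, and Silva \cite{Silva} proved continuity of the entropy on a large class of wreath products.

The discontinuities that we know of all require the support to change in the limit \cite{Ers,AAV,Silva}. The example closest to the present work is the lamplighter over the infinite dihedral group, see \cite{Ers,Silva}. A walk that drifts along the translation subgroup has positive entropy, and giving any positive weight to a reflection makes the base walk recurrent and the entropy zero. This jump occurs on the boundary of the simplex, where a generator disappears. To our knowledge, no discontinuity has been found in the interior. We show here that discontinuities can fill almost all of it.

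\subsection{Setup and main result}

Our example is built over the free product
\[
\Gamma:=\langle a,b,c\mid ab=ba,\ c^2=1\rangle=\dZ^2*(\dZ/2\dZ).
\]
Given a transitive action of $\Gamma$ on a set $\Omega$ with a base point $o$, the \emph{permutational lamplighter} $G=(\dZ/2\dZ)\wr_\Omega\Gamma$ consists of the pairs $(F,g)$, with $F\subset\Omega$ finite and $g\in\Gamma$, under the law
\[
(F,g)(F',g'):=(F\,\triangle\, gF',\,gg').
\]
It is generated by $a,b,c$ and the switch $t:=(\{o\},1)$. We measure word length in $G$ with respect to $\{a^{\pm1},b^{\pm1},c,t\}$, and in $\Gamma$ with respect to $\{a^{\pm1},b^{\pm1},c\}$. A subset of a group will be called \emph{generating} if it generates the group as a semigroup.

\begin{theorem}[Almost everywhere discontinuity]
\label{th:main}
There is a transitive action of $\Gamma$ whose lamplighter $G$ has the following property. For every finite generating set $S\subset G$ and Lebesgue-almost every $\mu\in\cP(S)$,
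\[
\limsup_{\mu'\to\mu,\ \mu'\in\dQ^S}h(\mu')<h(\mu)
\qquad\text{and}\qquad
\limsup_{\mu'\to\mu,\ \mu'\in\dQ^S}\ell(\mu')<\ell(\mu),
\]
where $\mu'$ ranges over the rational points of $\cP(S)$. In particular, $h$ and $\ell$ are discontinuous at almost every point of $\cP(S)$.
\end{theorem}

Thus, rounding the weights of a typical step distribution lowers its entropy by an amount that does not vanish with the rounding error. A single group works for all supports at once.

\begin{remark}[Sharpness]
\label{rk:usc}
On any group, $h$ and $\ell$ are infima of continuous functions on $\cP(S)$, and hence upper semi-continuous. By Baire's theorem, their continuity points form a dense $G_\delta$. Therefore ``almost every'' cannot be replaced by ``every''.
\end{remark}

\begin{remark}[The jumps are not removable]
By upper semi-continuity again, the low values taken at rational points persist on open sets. Consequently, neither $h$ nor $\ell$ agrees almost everywhere with a continuous function, on any non-empty open subset of $\cP(S)$.
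\end{remark}

\begin{remark}[Symmetric walks]
Our argument needs a non-zero drift. It does not decide whether $h$ and $\ell$ are continuous when restricted to the symmetric measures in $\cP(S)$.
\end{remark}

\subsection{Relation to the stability of recurrence}

A probability measure $\nu$ on $\Gamma$ induces a Markov chain on $\Omega$, with transition operator
\begin{equation}
\label{def:P}
Pu(x):=\sum_{g\in\Gamma}\nu(g)\,u(gx).
\end{equation}
Suppose that the support of $\nu$ is finite and generating, so that the chain is irreducible. Among symmetric $\nu$, comparison of Dirichlet forms shows that its recurrence does not depend on $\nu$. Theorem \ref{th:main} comes from a severe failure of this stability outside the symmetric case. Let $\pi\colon\Gamma\to\dZ^2$ be the homomorphism sending $a,b,c$ to $(1,0),(0,1),(0,0)$, and define the \emph{drift} of $\nu$ by
\[
(m_1,m_2):=\sum_{g\in\Gamma}\nu(g)\,\pi(g).
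\]
When $m_1\neq0$, we call $\theta:=m_2/m_1$ the \emph{slope} of $\nu$.

\begin{theorem}[Recurrence depends on the slope]
\label{th:action}
There exist a transitive action of $\Gamma$ on an infinite set $\Omega$, a point $o\in\Omega$ with $ao\ne o$, and a Lebesgue-null set $\cN\subset\dR$ such that
\begin{equation}
\label{growth}
\forall r\ge1,\qquad \#\{go:\ |g|\le r\}\le 13\,r,
\end{equation}
and such that the following holds. For every $\nu$ with finite generating support and $m_1\ne0$, the chain \eqref{def:P} is recurrent if $\theta\in\dQ$, and transient if $\theta\notin\cN$.
\end{theorem}

\section{Proof of Theorem \ref{th:main}}

We first show that the lamps contribute to $h$ and $\ell$ exactly when the induced chain is transient, which reduces Theorem \ref{th:main} to Theorem \ref{th:action} (Section \ref{sec:lamps}). We then construct the action (Section \ref{sec:action}), build test functions adapted to it (Section \ref{sec:test}), and use them to estimate escape probabilities (Section \ref{sec:escape}).

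The following informal picture may help; it is not used in the proofs. The set $\Omega$ contains a line, along which the drift $m_1$ carries the walker to infinity. Infinitely many bridges join the two halves of the line, and each may return the walker upstream. A bridge is a chain of long wheels, and a wheel transports the walker only as fast as it turns. Each wheel stops turning for one value of $\theta$. We place these values so that a given bridge is very hard to cross for most slopes, but much easier near one prescribed rational.

\subsection{Lamps and transience}
\label{sec:lamps}

In this section, we fix an action as in Theorem \ref{th:action}, a finite generating set $S\subset G$ and $\mu\in\cP(S)$. We write $X_n=(F_n,Z_n)$, and we let $\bar\mu$ be the image of $\mu$ in $\Gamma$. Thus $Z_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\bar\mu$.

The link between lamps and transience goes back to Kaimanovich and Vershik \cite{KV}. For permutational wreath products it passes through the \emph{inverted orbit}
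\[
O_n(x):=\{Z_0x,\ldots,Z_{n-1}x\},
\]
see Bartholdi and Erschler \cite{BE} and Amir and Vir\'ag \cite{AV}. The sequence $x,\ g_jx,\ g_{j-1}g_jx,\ldots$ is a trajectory of the chain \eqref{def:P} with $\nu=\bar\mu$. Writing $\tau_x$ for its first return time to $x$, we get
\begin{equation}
\label{inverted}
\PP\big(Z_jx\notin O_j(x)\big)=\PP_x(\tau_x>j).
\end{equation}
We need the following version of this classical circle of ideas, valid for arbitrary supports.

\begin{proposition}[Contribution of the lamps]
\label{pr:lamps}
If the chain induced by $\bar\mu$ is recurrent, then $h(\mu)=h(\bar\mu)$ and $\ell(\mu)=\ell(\bar\mu)$. If it is transient, then $h(\mu)>h(\bar\mu)$ and $\ell(\mu)>\ell(\bar\mu)$.
\end{proposition}

\begin{proof}
The letter $C$ denotes constants depending only on $S$. In all cases,
\begin{equation}
\label{trivial}
H(X_n)=H(Z_n)+H(F_n\mid Z_n),\qquad |X_n|\ge|Z_n|+\#F_n.
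\end{equation}

\emph{The recurrent case.} Let $A\subset\Omega$ be the union of the first coordinates of the elements of $S$. Then $F_n\subset\bigcup_{x\in A}O_n(x)$, so \eqref{inverted} gives $\EE[\#F_n]=o(n)$. By \eqref{growth}, $F_n$ is also contained in a deterministic set of $Cn$ points. Let $\eta$ be the binary entropy function. Sub-additivity of entropy and concavity of $\eta$ yield
\[
H(F_n)\le Cn\,\eta\left(\frac{\EE[\#F_n]}{Cn}\right)=o(n),
\]
and hence $h(\mu)=h(\bar\mu)$.

For the rate of escape, fix $r\ge1$ and let $n$ be a multiple of $r$. Concatenate geodesic words for the increments $Z_{(j-1)r}^{-1}Z_{jr}$, $1\le j\le n/r$. Each point of $F_n$ can be written $Z_{jr}wo$ with $0\le j<n/r$ and $|w|\le Cr$, and it is switched on by inserting $wtw^{-1}$ after the first $j$ increments. The resulting word represents $X_n$, so
\[
\EE|X_n|\le \frac nr\,\EE|Z_r|+(2Cr+1)\,\EE[\#F_n].
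\]
Dividing by $n$ and letting $n\to\infty$, then $r\to\infty$, gives $\ell(\mu)\le\ell(\bar\mu)$. The reverse inequality follows from \eqref{trivial}.

\emph{The transient case.} Set $p:=\PP_o(\tau_o=\infty)>0$. Write each of $t,a,a^{-1}$ as a product of elements of $S$. Concatenating these words in the orders $t\,a\,a^{-1}$ and $a\,t\,a^{-1}$ shows that $(\{o\},1)$ and $(\{ao\},1)$ both lie in the support of $\mu^{*r}$, for some $r\ge1$. There is therefore $\delta>0$ such that the blocks $X_{(j-1)r}^{-1}X_{jr}$ can be sampled independently as follows. With probability $\delta$ the block is \emph{marked}, and a fair coin chooses between those two elements. Otherwise, it is drawn from a residual distribution.

Let $\cG$ be the $\sigma$-field generated by the marks and the unmarked blocks. All the $Z_{jr}$ are $\cG$-measurable. Given $\cG$, the configuration $F_{nr}$ is uniform on a coset of the $\mathbb F_2$-span of the pairs
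\[
\{Z_{(j-1)r}\,o,\ Z_{(j-1)r}\,ao\},\qquad j\le n\text{ marked}.
\]
Let $V$ be the union of these pairs. A basis extracted from them must still cover $V$, so the span has dimension at least $\#V/2$. Moreover, each point of $V$ belongs to $F_{nr}$ with conditional probability $1/2$. Thus,
\[
H(F_{nr}\mid Z_{nr})\ge H(F_{nr}\mid\cG)\ge\frac{\log2}{2}\,\EE[\#V],\qquad \EE[\#F_{nr}]\ge\frac12\,\EE[\#V].
\]
By \eqref{inverted}, the point $Z_{(j-1)r}o$ differs from all the $Z_{ir}o$, $i<j-1$, with probability at least $p$. This event is independent of the $j$-th mark. Hence $\EE[\#V]\ge n\delta p$, and \eqref{trivial} gives both strict inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}, assuming Theorem \ref{th:action}]
The image of $S$ in $\dZ^2$ generates $\dZ^2$ as a semigroup, so it is not contained in an affine line. The affine map sending $\mu\in\cP(S)$ to the drift of $\bar\mu$ therefore has rank two, and preimages of null sets are null. It follows that almost every $\mu$ satisfies $m_1\ne0$ and $\theta\notin\cN$, and so induces a transient chain.

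Fix such a $\mu$. Every rational $\mu'$ close enough to $\mu$ has $m_1\neq 0$ and a rational slope, and so induces a recurrent chain. Applying Proposition \ref{pr:lamps} to $\mu'$ and to $\mu$, and Remark \ref{rk:usc} on the group $\Gamma$, we obtain
\[
\limsup_{\mu'\to\mu,\ \mu'\in\dQ^S}h(\mu')=\limsup_{\mu'\to\mu,\ \mu'\in\dQ^S}h(\bar\mu')\le h(\bar\mu)<h(\mu).
\]
The same line holds with $\ell$ in place of $h$.
\end{proof}

\subsection{Construction of the action}
\label{sec:action}

Choose a sequence $(q_k)_{k\ge1}$ of rationals, with $|q_k|\le k$, in which every rational occurs infinitely often. For $k\ge1$, set
\[
M_k:=2^{8^k},\qquad L_k:=2M_k^3+M_k,\qquad N_k:=4^kM_k,
\]
and consider the following grid, which has a small gap around $q_k$:
\[
\Theta_k:=\left\{\vartheta\in M_k^{-1}\dZ\ :\ |\vartheta|\le k+1,\quad|\vartheta-q_k|\ge2^{-k}\right\}.
\]
Note that
\begin{equation}
\label{size}
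M_k\le\#\Theta_k\le(2k+3)M_k.
\end{equation}
We write $M,L$ for $M_k,L_k$ when $k$ is clear from the context. The set $\Omega$ is assembled from the following pieces, on each of which $a$ and $b$ commute.

\begin{itemize}
\item The \emph{line} is a copy of $\dZ$, with $ax=x+1$ and $bx=x$. Its origin is the base point $o$.
\item A \emph{wheel} of type $k$ and parameter $\vartheta\in\Theta_k$ is a copy of $\dZ/2L\dZ$, with
\[
ax=x-\vartheta M,\qquad bx=x+M.
\]
Its \emph{entrance} is $\Kin:=\{0,\ldots,M-1\}$, and its \emph{exit} is $\Kout:=L+\Kin$.
\item A \emph{bridge} of type $k$ is a sequence of disjoint wheels of type $k$, in any order, containing exactly $M$ wheels of each parameter $\vartheta\in\Theta_k$.
\end{itemize}

Take $N_k$ bridges of type $k$ for each $k\ge 1$, and list them as $B_1,B_2,\ldots$ by non-decreasing type. We let $\Omega$ be the disjoint union of the line and of all the bridges, and we put
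\[
x_n:=4^n\cdot\#(B_1\cup\cdots\cup B_n).
\]
The involution $c$ connects the pieces. For each bridge $B_n$, of type $k$ say, and each $0\le i<M_k$, it exchanges:
\begin{itemize}
\item the point $x_n+i$ of the line with the point $i$ of the first wheel;
\item the point $L+i$ of each wheel but the last with the point $i$ of the next wheel;
\item the point $L+i$ of the last wheel with the point $-x_n-i$ of the line.
\end{itemize}
All other points are fixed by $c$. The points $\pm(x_n+i)$ are the \emph{anchors} of $B_n$, and $B_n^+$ denotes the union of $B_n$ and its anchors. The anchors satisfy $x_n\le|x|<2x_n\le x_{n+1}/2$. In particular, the sets $B_n^+$ are disjoint and $c$ is well defined.

We have thus defined an action of $\Gamma$. It is transitive: powers of $b$ bring any point of a wheel to its entrance, and $c$ then moves it to the previous wheel or to the line.

\begin{lemma}[Linear growth]
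The bound \eqref{growth} holds.
\end{lemma}

\begin{proof}
To reach $B_j^+$ from $o$, a path must run along one of the two segments $\pm[x_j/2,x_j]$ of the line, and so has length at least $x_j/2$. If $x_1>2r$, the ball of radius $r$ is therefore contained in $[-r,r]$. Otherwise, let $n$ be the largest index with $x_n\le2r$. The ball is then contained in the union of $B_1,\ldots,B_n$ and of the segment $[-2x_n-r,2x_n+r]$. This set has at most $5x_n+2r+1\le13r$ points.
\end{proof}

\subsection{Test functions}
\label{sec:test}

From now on, we fix $\nu$ as in Theorem \ref{th:action}, with slope $\theta$. The letter $C$ denotes finite constants that depend only on $\nu$ and may change from line to line. For functions on $\Omega$ and $A\subset\Omega$, we write
\[
\langle f,u\rangle_A:=\sum_{x\in A}f(x)u(x),\qquad \|f\|_A^2:=\langle f,f\rangle_A,\qquad
\|\nabla u\|_A^2:=\sum_{s\in\{a,b,c\}}\|u\circ s-u\|_A^2,
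\]
and we omit $A$ when $A=\Omega$. The average of $u$ over a finite set $A$ is denoted by $u_A$.

Our first step is to replace $P-I$ by the transport operator
\[
Du:=m_1\,(u\circ a-u)+m_2\,(u\circ b-u),
\]
which depends on $\nu$ only through its drift. For zero drift, the next lemma is the familiar sector condition for centered walks, see \cite{Var,Mat06}.

\begin{lemma}[Reduction to the drift]
\label{lm:sector}
If $u$ is finitely supported and $\|\nabla\psi\|<\infty$, then
\[
\big|\langle\psi,(P-I)u\rangle-\langle\psi,Du\rangle\big|\le C\,\|\nabla\psi\|\,\|\nabla u\|.
\]
\end{lemma}

\begin{proof}
Set $\beta(g):=\langle\psi,u\circ g-u\rangle$ and $E:=\|\nabla\psi\|\|\nabla u\|$. Since $\Gamma$ acts by bijections, we have $\|u\circ g-u\|\le|g|\,\|\nabla u\|$, and similarly for $\psi$. Hence, for $g,g'\in\Gamma$,
\[
|\beta(gg')-\beta(g)-\beta(g')|=\big|\langle\psi\circ g'^{-1}-\psi,\ u\circ g-u\rangle\big|\le|g|\,|g'|\,E.
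\]
As $\beta(1)=0$, this gives $|\beta(s)+\beta(s^{-1})|\le E$ for $s\in\{a,b\}$, and $|\beta(c)|\le E$. Expanding $g$ as a geodesic word, we deduce that
\[
\big|\beta(g)-\pi_1(g)\beta(a)-\pi_2(g)\beta(b)\big|\le|g|^2E,
\]
where $\pi_1,\pi_2$ are the coordinates of $\pi$. It remains to average with respect to $\nu$.
\end{proof}

Each wheel $W$ is invariant under $a$ and $b$, so
\begin{equation}
\label{constants}
\langle1,Du\rangle_W=0.
\end{equation}
Call a type $k$ \emph{admissible} if $|\theta|\le k$ and $|\theta-\vartheta|\ge M_k^{-2}$ for all $\vartheta\in\Theta_k$. The following lemma is the main estimate. It says that a wheel behaves like a resistor, whose resistance blows up as $\theta$ approaches its parameter.

\begin{lemma}[Crossing a wheel]
\label{lm:wheel}
Let $W$ be a wheel of admissible type $k$ and parameter $\vartheta$, let $\sigma\in\{0,1\}$, and set
\[
\rho:=\frac1{M|\theta-\vartheta|}.
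\]
There is a function $\varphi\colon W\to[-\rho,\rho]$, equal to $0$ on $\Kin$ and to $\sigma\rho$ on $\Kout$, such that
\begin{enumerate}[(i)]
\item $\|\varphi\circ a-\varphi\|_W^2+\|\varphi\circ b-\varphi\|_W^2\le Ck^2\rho$;
\item $\big|\langle\varphi,Du\rangle_W-m_1(u_{\Kout}-u_{\Kin})\big|\le Ck^2\sqrt\rho\,\|\nabla u\|_W$ for every $u\colon\Omega\to\dR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d:=|\theta-\vartheta|$ and $T:=\lceil1/d\rceil$. By admissibility,
\begin{equation}
\label{T}
T\le M^2,\qquad 1\le dT\le 2k+2.
\end{equation}
Choose $\varepsilon,\varepsilon'\in\{0,1\}$ with $\varepsilon'-\varepsilon=\sigma\,\mathrm{sign}(\theta-\vartheta)$. Let $I$ be the interval of $TM$ points lying just before $\Kin$ if $\varepsilon=1$, and just after it otherwise. Let $J$ be the interval of $TM$ points lying just after $\Kout$ if $\varepsilon'=1$, and just before it otherwise. The two arcs between the entrance and the exit have $2M^3\ge2TM$ points each, so $I,J,\Kin,\Kout$ are disjoint.

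Let $f\colon W\to[0,1]$ be the trapezoid that rises along $I$ and falls along $J$:
\[
f(x)-f(x-1)=\frac{\mathbf 1_I(x)-\mathbf 1_J(x)}{TM}.
\]
Then $f=\varepsilon$ on $\Kin$ and $f=\varepsilon'$ on $\Kout$. Consequently, the function
\[
\varphi:=\frac{f-\varepsilon}{M(\theta-\vartheta)}
\]
has the required range and boundary values. For $|j|\le(k+1)M$, we have
\[
\|f(\cdot+j)-f\|_W^2\le\frac{2j^2}{TM}\le2(k+1)^2Md.
\]
Since $a$ and $b$ are translations of this kind, (i) follows.

For (ii), we use two estimates on averages, which hold for $J$ as well as for $I$:
\begin{eqnarray}
|u_{I+r}-u_I|&\le&\frac{k+1}{\sqrt{TM}}\,\|\nabla u\|_W\qquad\text{whenever }|r|\le(k+1)M,\label{shift}\\
|u_I-u_K|&\le&\sqrt{T/M}\,\|\nabla u\|_W,\label{gate}
\end{eqnarray}
where $K=\Kin$ for $I$, and $K=\Kout$ for $J$. To prove the first, let $I'=\{s,\ldots,s+TM-1\}$ be any translate of $I$. For $0\le r\le M$,
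\[
TM\,(u_{I'+r}-u_{I'})=\sum_{i=0}^{r-1}\big[u(s+i+TM)-u(s+i)\big].
\]
The right-hand side is a sum of at most $TM$ distinct increments $u(bx)-u(x)$, so its modulus is at most $\sqrt{TM}\,\|\nabla u\|_W$. Using this at most $k+1$ times gives \eqref{shift}. For the second, note that $I$ is the disjoint union of $T$ translates $K+jM$ with $|j|\le T$. Each $M(u_{K+jM}-u_K)$ is, up to sign, a sum of at most $TM$ distinct increments, and \eqref{gate} follows in the same way.

Now, summation by parts gives, for all $r\in\dZ$,
\[
\big\langle f,\ u(\cdot+r+1)-u(\cdot+r)\big\rangle_W=u_{J+r}-u_{I+r}.
\]
Summing over $r$ and using \eqref{shift}, we find that for $|j|\le(k+1)M$,
\[
\big|\langle f,u(\cdot+j)-u\rangle_W-j\,(u_J-u_I)\big|\le2(k+1)^2\sqrt{M/T}\,\|\nabla u\|_W.
\]
We apply this with $j=-\vartheta M$ and with $j=M$. Recalling that $m_2=m_1\theta$, and using \eqref{gate} and then \eqref{T}, we get
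\begin{eqnarray*}
\big|\langle f,Du\rangle_W-m_1M(\theta-\vartheta)(u_{\Kout}-u_{\Kin})\big|&\le&C\left(k^2\sqrt{M/T}+d\sqrt{MT}\right)\|\nabla u\|_W\\
&\le&Ck^2\sqrt{Md}\,\|\nabla u\|_W.
\end{eqnarray*}
Dividing by $Md$ and invoking \eqref{constants} proves (ii).
\end{proof}

Resistances in series add up. The sum of $\rho$ over all the wheels of a bridge of type $k$ is
\[
R_k:=\sum_{\vartheta\in\Theta_k}\frac1{|\theta-\vartheta|}.
\]
When $k$ is admissible, \eqref{size} implies that
\begin{equation}
\label{Rlarge}
M_k\le\#\Theta_k\le(2k+1)R_k,
\end{equation}
and in particular $R_k\ge1$.

\begin{lemma}[Crossing a bridge]
\label{lm:bridge}
Let $B_n$ be a bridge of admissible type $k$, and let $\sigma\in\{0,1\}$. There is a function $\varphi_n^\sigma\colon B_n\to[-2R_k,2R_k]$, equal to $0$ on the first entrance and to $\sigma R_k$ on the last exit, and invariant under $c$ on the rest of $B_n$, such that
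\begin{enumerate}[(i)]
\item $\|\varphi_n^\sigma\circ a-\varphi_n^\sigma\|_{B_n}^2+\|\varphi_n^\sigma\circ b-\varphi_n^\sigma\|_{B_n}^2\le Ck^2R_k$;
\item $\big|\langle\varphi_n^\sigma,Du\rangle_{B_n}-m_1\big(u(-x_n)-u(x_n)\big)\big|\le Ck^2\sqrt{R_k}\,\|\nabla u\|_{B_n^+}$ for every $u\colon\Omega\to\dR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the function of Lemma \ref{lm:wheel} on each wheel. On every wheel but the first, add the constant that makes its value at the entrance equal to the value at the previous exit. All assertions except (ii) are then immediate.

By \eqref{constants}, the added constants do not affect the pairing with $Du$. Summing Lemma \ref{lm:wheel}(ii) over the wheels and using the Cauchy--Schwarz inequality, we obtain
\[
\Big|\langle\varphi_n^\sigma,Du\rangle_{B_n}-m_1\sum_{W\subset B_n}\big(u_{\Kout(W)}-u_{\Kin(W)}\big)\Big|\le Ck^2\sqrt{R_k}\,\|\nabla u\|_{B_n}.
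\]
Let $A_+$ and $A_-$ be the sets of positive and negative anchors of $B_n$. The sum over $W$ differs from $u_{A_-}-u_{A_+}$ by $1/M$ times a signed sum of $(M\#\Theta_k+1)M$ distinct increments $u(cx)-u(x)$, with $x\in B_n^+$. This difference is at most $\sqrt{\#\Theta_k+1}\,\|\nabla u\|_{B_n^+}$ in modulus. Finally,
\[
|u_{A_\pm}-u(\pm x_n)|\le\sqrt M\,\|\nabla u\|_{B_n^+}.
\]
By \eqref{Rlarge}, these errors are absorbed in the right-hand side of (ii).
\end{proof}

We conclude this section by showing that the gap in $\Theta_k$ lowers the resistance by an unbounded factor.

\begin{lemma}[Resistance of a bridge]
\label{lm:R}
If $\theta=q_k$, then $k$ is admissible and
\[
R_k\le(2k+3)\,2^{-k}N_k.
\]
On the other hand, there is a null set $\cN\subset\dR$, not depending on $\nu$, such that if $\theta\notin\cN$, then all large enough $k$ are admissible and satisfy
\[
R_k\ge(\log2)\,2^kN_k.
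\]
\end{lemma}

\begin{proof}
If $\theta=q_k$, then $|\theta-\vartheta|\ge2^{-k}\ge M_k^{-2}$ for all $\vartheta\in\Theta_k$, and the first claim follows from \eqref{size}.

Next, the set of $\theta$ such that $|\theta-q_k|<2^{-k}$ or $\mathrm{dist}(\theta,\Theta_k)<M_k^{-2}$ has measure at most $2^{1-k}+(4k+6)/M_k$, which is summable in $k$. Let $\cN$ consist of the points that lie in infinitely many of these sets. It is null by the Borel--Cantelli lemma.

If $\theta\notin\cN$ and $k$ is large, then $k$ is admissible and $|\theta-q_k|\ge2^{-k}$. Suppose that $\theta>q_k$, the other case being symmetric. The $M$ points of $M^{-1}\dZ\cap(\theta,\theta+1]$ then all belong to $\Theta_k$, and the $i$-th of them is within $i/M$ of $\theta$. Hence
\[
R_k\ge\sum_{i=1}^M\frac Mi\ge M\log M=(\log2)\,8^kM=(\log 2)\,2^kN_k.\qedhere
\]
\end{proof}

\subsection{Escape probabilities}
\label{sec:escape}

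We now prove the two remaining assertions of Theorem \ref{th:action}. The method is an elementary form of the variational approach to non-reversible capacities, for which see Gaudilli\`ere and Landim \cite{GL}.

Given a finite set $\Lambda\subset\Omega$ containing $o$, let $p_\Lambda$ be the probability that the chain started at $o$ leaves $\Lambda$ before returning to $o$. As $\Lambda$ increases to $\Omega$, this number decreases to $\PP_o(\tau_o=\infty)$. Consider the function
\[
u(x):=\PP_x(\text{the chain visits }o\text{ before }\Omega\setminus\Lambda),
\]
where time $0$ counts, so that $u(o)=1$ and $u=0$ outside $\Lambda$. The function $(I-P)u$ equals $p_\Lambda$ at $o$, vanishes on $\Lambda\setminus\{o\}$, and is non-positive outside $\Lambda$. Its total sum is zero, because $\Gamma$ acts by bijections. Therefore,
\begin{equation}
\label{l1}
\sum_{x\in\Omega}|(I-P)u(x)|=2p_\Lambda.
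\end{equation}
Moreover,
\[
p_\Lambda=\langle u,(I-P)u\rangle=\frac12\sum_{g\in\Gamma}\nu(g)\,\|u\circ g-u\|^2.
\]
Since $a,b,c$ are products of elements of the support of $\nu$, it follows that
\begin{equation}
\label{energy}
\|\nabla u\|\le C\sqrt{p_\Lambda}.
\end{equation}

\begin{proposition}[Rational slopes]
If $\theta\in\dQ$, the chain is recurrent.
\end{proposition}

\begin{proof}
Pick $k$ such that $q_k=\theta$. For each bridge $B_n$ of type $k$, define $\psi_n$ to be $1$ on $\{x\in\dZ:|x|<x_n\}$ and on $B_1,\ldots,B_{n-1}$, to be $\varphi_n^0$ on $B_n$, and to be $0$ elsewhere.

This function is invariant under $c$. Its increments under $a$ and $b$ are supported in $B_n^+\cup\{x_n-1\}$, and these sets are disjoint for distinct $n$. By Lemma \ref{lm:bridge}(i), we have $\|\nabla\psi_n\|^2\le Ck^2R_k$. The contribution of the line to $\langle\psi_n,Du\rangle$ telescopes to
\[
m_1\big(u(x_n)-u(1-x_n)\big),
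\]
and that of $B_1,\ldots,B_{n-1}$ vanishes by \eqref{constants}. We add the contribution of $B_n$, given by Lemma \ref{lm:bridge}(ii). The main terms cancel, except for $m_1(u(-x_n)-u(1-x_n))$, which is at most $C\|\nabla u\|_{B_n^+}$ in modulus. Thus,
\[
|\langle\psi_n,Du\rangle|\le Ck^2\sqrt{R_k}\,\|\nabla u\|_{B_n^+}.
\]

Let $\psi$ be the average of the $N_k$ functions $\psi_n$, and set $\delta_k:=k^2\sqrt{R_k/N_k}$. By disjointness and the Cauchy--Schwarz inequality,
\[
\|\nabla\psi\|\le C\delta_k,\qquad|\langle\psi,Du\rangle|\le C\delta_k\,\|\nabla u\|.
\]
Now $\psi(o)=1$ and $\psi$ has finite support. Whenever $\Lambda$ contains this support, Lemma \ref{lm:sector} and \eqref{energy} give
\[
p_\Lambda=\langle\psi,(I-P)u\rangle\le C\delta_k\,\|\nabla u\|\le C\delta_k\sqrt{p_\Lambda}.
\]
By Lemma \ref{lm:R}, we conclude that $\PP_o(\tau_o=\infty)\le C\delta_k^2\le Ck^52^{-k}$. Since $\theta$ occurs infinitely often in the sequence $(q_k)$, this probability is zero.
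\end{proof}

\begin{proposition}[Typical slopes]
If $\theta\notin\cN$, the chain is transient.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:R}, we can choose $k_0$ such that all types $k\ge k_0$ are admissible and
\begin{equation}
\label{tail}
\sum_{k\ge k_0}\frac{k^4N_k}{R_k}\le\frac12.
\end{equation}
On the line, set $\psi:=\mathbf 1_{\{x<0\}}$. On a bridge $B_n$ of type $k\ge k_0$, set $\psi:=\varphi_n^1/R_k$. On the finitely many other bridges, set $\psi:=0$. This function does not depend on $\Lambda$, satisfies $|\psi|\le2$, and is invariant under $c$ outside a finite set. By Lemma \ref{lm:bridge}(i) and \eqref{tail}, we have $\|\nabla\psi\|<\infty$.

The line contributes $m_1u(o)=m_1$ to $\langle\psi,Du\rangle$. Since $0\le u\le1$, Lemma \ref{lm:bridge}(ii) shows that the contribution of a bridge $B_n$ of type $k\ge k_0$ has modulus at most
\[
\frac{|m_1|}{R_k}+\frac{Ck^2}{\sqrt{R_k}}\,\|\nabla u\|_{B_n^+}.
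\]
Summing over $n$, and using \eqref{tail} together with the Cauchy--Schwarz inequality, we get
\[
|\langle\psi,Du\rangle|\ge\frac{|m_1|}2-C\|\nabla u\|.
\]
On the other hand, $|\langle\psi,(I-P)u\rangle|\le4p_\Lambda$ by \eqref{l1}. Lemma \ref{lm:sector} and \eqref{energy} now yield
\[
\frac{|m_1|}2\le4p_\Lambda+C\sqrt{p_\Lambda},
\]
where $C$ does not depend on $\Lambda$. As $m_1\neq0$, the numbers $p_\Lambda$ are bounded away from zero, so the chain is transient.
\end{proof}

This establishes Theorem \ref{th:action}, and with it Theorem \ref{th:main}.

\begin{thebibliography}{99}

\bibitem{AAV} G. Amir, O. Angel and B. Vir\'ag. Amenability of linear-activity automaton groups. \emph{J. Eur. Math. Soc.} 15, 2013.

\bibitem{AV} G. Amir and B. Vir\'ag. Speed exponents of random walks on groups. \emph{Int. Math. Res. Not.}, 2017.

\bibitem{Avez} A. Avez. Entropie des groupes de type fini. \emph{C. R. Acad. Sci. Paris} 275, 1972.

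\bibitem{BE} L. Bartholdi and A. Erschler. Growth of permutational extensions. \emph{Invent. Math.} 189, 2012.

\bibitem{Der} Y. Derriennic. Quelques applications du th\'eor\`eme ergodique sous-additif. \emph{Ast\'erisque} 74, 1980.

\bibitem{Ers} A. Erschler. On continuity of range, entropy and drift for random walks on groups. In \emph{Random Walks, Boundaries and Spectra}, Progr. Probab. 64, Birkh\"auser, 2011.

\bibitem{EK} A. Erschler and V. A. Kaimanovich. Continuity of asymptotic characteristics for random walks on hyperbolic groups. \emph{Funct. Anal. Appl.} 47, 2013.

\bibitem{GL} A. Gaudilli\`ere and C. Landim. A Dirichlet principle for non reversible Markov chains and some recurrence theorems. \emph{Probab. Theory Related Fields} 158, 2014.

\bibitem{Gou} S. Gou\"ezel. Analyticity of the entropy and the escape rate of random walks in hyperbolic groups. \emph{Discrete Anal.}, 2017.

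\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem{Led} F. Ledrappier. Regularity of the entropy for random walks on hyperbolic groups. \emph{Ann. Probab.} 41, 2013.

\bibitem{Mat06} P. Mathieu. Carne--Varopoulos bounds for centered random walks. \emph{Ann. Probab.} 34, 2006.

\bibitem{Mat15} P. Mathieu. Differentiating the entropy of random walks on hyperbolic groups. \emph{Ann. Probab.} 43, 2015.

\bibitem{MS} P. Mathieu and A. Sisto. Deviation inequalities for random walks. \emph{Duke Math. J.} 169, 2020.

\bibitem{Silva} E. Silva. Continuity of asymptotic entropy on wreath products. Preprint, 2025.

\bibitem{Var} S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 31, 1995.

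\end{thebibliography}
\end{document}
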